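\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\rel}{\mathbb}
\newcommand{\clo}{\mathscr}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\Ptime}{\textsf{P}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Height 1 identities that imply tractability]{Height 1 identities that imply tractability\\ (for constraint satisfaction problems over Ramsey structures)}
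\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bodirsky--Pinsker conjecture predicts that identities satisfied by polymorphisms make infinite-domain constraint satisfaction problems (CSPs) tractable, as they do over finite domains. We construct a decreasing chain of sets of height~1 conditions with two properties. A finite structure satisfies some member of the chain if and only if it has a Siggers polymorphism. Every member implies polynomial-time tractability for all finite-signature reducts of $\omega$-categorical Ramsey structures. In particular, the tractability part of the Bulatov--Zhuk theorem transfers along minion homomorphisms to all these templates.

The algorithm decides in polynomial time whether a relaxation by linear inequalities and integer equations succeeds on some finite part of the template, however large that part has to be. For Ramsey templates, this reduces the conjecture to an implication between identities, which we leave open.
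\end{abstract}

\maketitle

\section{Introduction}

A \emph{constraint satisfaction problem} (CSP) asks for values of finitely many variables that satisfy a list of constraints. The available constraints are fixed by a relational structure $\rel B$, the \emph{template}: $\CSP(\rel B)$ is the problem of deciding whether a given finite structure has a homomorphism to $\rel B$. Finite templates give problems such as 2-\textsc{Sat} and 3-coloring. Acyclicity of digraphs, and many problems of temporal and spatial reasoning, need an infinite template.

Over finite domains, one identity in the polymorphism clone $\Pol(\rel B)$ decides the complexity. A \emph{Siggers operation} is an operation satisfying
\[
 s(x,y,x,z,y,z)\approx s(y,x,z,x,z,y).
\]

\begin{theorem}[Bulatov--Zhuk \cite{Bul17,Zhu20}]\label{thm:bz}
Let $\rel D$ be a finite template. If $\rel D$ has a Siggers polymorphism, then $\CSP(\rel D)$ is in \Ptime. Otherwise it is \NP-complete.
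\end{theorem}

The central problem for infinite templates is the following conjecture of Bodirsky and Pinsker \cite{BPP21}, in the form given to it in \cite{BOP18,BKOPP19}.

\begin{conjecture}\label{conj:bp}
Let the template $\rel B$ be a first-order reduct of a finitely bounded homogeneous structure. If $\Pol(\rel B)$ has no uniformly continuous minion homomorphism to the clone of projections, then $\CSP(\rel B)$ is in \Ptime.
\end{conjecture}

When such a homomorphism exists, the CSP is \NP-complete \cite{BOP18}. What is missing is a way to turn identities into algorithms. Three general methods are in use. The first is Datalog \cite{BD13}. The second is a reduction to Theorem~\ref{thm:bz}, which needs \emph{canonical} polymorphisms, i.e., polymorphisms that act on orbits of tuples \cite{BM16}. Both fail for some tractable reducts of $(\mathbb Q,<)$. The third is \emph{sampling}: one runs a finite-domain algorithm on a large enough finite substructure of $\rel B$ \cite{BMT13,VZ21}. Sampling solves the tractable reducts of $(\mathbb Q,<)$ \cite{Mot25} and certain extensions of them \cite{BG26}. It needs samples of polynomial size, and already the random graph has none once non-edges can be expressed.

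There is also an obstacle on the algebraic side. Bodirsky, Mottet, Ol\v s\'ak, Opr\v sal, Pinsker, and Willard \cite{BMOOPW19} showed that every non-trivial height~1 condition fails in some tractable template within the scope of the conjecture. So no single condition can play the role of the Siggers identity, although a chain of weaker and weaker conditions might. Two questions arise.
\begin{enumerate}
\item Do the height~1 identities of a tractable finite template also make an infinite template tractable?
\item Is there a chain that specializes to the Siggers criterion over finite domains and yields an algorithm over infinite ones?
\end{enumerate}

\subsection*{Contributions}
We answer both questions positively for \emph{Ramsey templates}, i.e., for finite-signature first-order reducts of $\omega$-categorical Ramsey structures. These include the reducts of $(\mathbb Q,<)$, of the random graph, hypergraphs and partial order, and of the homogeneous tree structure used in phylogeny.

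\begin{theorem}\label{thm:main}
There are sets $\Theta_3\supseteq\Theta_4\supseteq\cdots$ of height~1 conditions with the following properties.
\begin{enumerate}
\item If $\rel B$ is a Ramsey template and $\Pol(\rel B)$ satisfies some $\Theta_k$, then $\CSP(\rel B)$ is in \Ptime.
\item If $\rel D$ is a finite template, then $\Pol(\rel D)$ satisfies some $\Theta_k$ if and only if it contains a Siggers operation.
\end{enumerate}
If $\rel B$ in \textup{(1)} is also a first-order reduct of a finitely bounded homogeneous structure $\rel H$, then it suffices that $\Theta_k$ be satisfied modulo $\Aut(\rel H)$.
\end{theorem}

\begin{corollary}\label{cor:transfer}
Let $\rel D$ be a finite template with a Siggers polymorphism, and let $\rel B$ be a Ramsey template. If there is a minion homomorphism $\Pol(\rel D)\to\Pol(\rel B)$, then $\CSP(\rel B)$ is in \Ptime. If $\rel B$ is a first-order reduct of a finitely bounded homogeneous structure $\rel H$, then it suffices that $\Pol(\rel B)$ satisfy the height~1 conditions of $\Pol(\rel D)$ modulo $\Aut(\rel H)$.
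\end{corollary}

No canonicity is assumed. For finite $\rel B$ the corollary follows from a reduction of $\CSP(\rel B)$ to $\CSP(\rel D)$ \cite{BOP18}. For infinite $\rel B$, minion homomorphisms do not give reductions in general: the projections map into every clone, and some Ramsey templates have undecidable CSPs.

The algorithm behind these results looks for a \emph{$k$-coherent family} (Definition~\ref{def:coherent}). This is a finite set of partial solutions that survives level $k$ of both the Sherali--Adams relaxation and the cohomological consistency algorithm of \'O~Conghaile \cite{OC22}. No bound is placed on its size.

\begin{theorem}\label{thm:algorithm}
For every Ramsey template $\rel B$ and every $k$, one can decide in polynomial time whether an instance of $\CSP(\rel B)$ has a $k$-coherent family.
\end{theorem}

Thus the size of samples is irrelevant for these relaxations. On Ramsey templates, the algorithm covers the Datalog and canonical methods. It also gives tractability from block-symmetric polymorphisms, and for templates all of whose finite substructures have bounded width (Proposition~\ref{prop:examples}).

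We do not prove Conjecture~\ref{conj:bp}. For Ramsey templates it now follows from the purely algebraic statement that its hypothesis implies some $\Theta_k$ (Question~\ref{q:open}). The Ramsey assumption is an additional one, and it fails for some $\omega$-categorical structures \cite{EHN19,BHJN26}.

Several ideas come from earlier work. The use of extreme amenability to make objects invariant follows \cite{BPT13}; Evans \cite{Eva} applies it to linear functionals, much as Lemma~\ref{lem:lift} does. The winning condition of our game resembles the size-change principle \cite{LJB01}, and parity games describe properties of finite unfoldings in \cite{CDK25}. Characterizations of relaxations by identities are well established; the closest are in \cite{BGWZ20,BHZ26,Zhu25}. Item (2) of Theorem~\ref{thm:main} needs the fact that cohomological consistency solves finite Taylor templates, a question studied in \cite{OC22,LP25}. Having no published proof to cite, we give one in Section~\ref{sec:finite}. Its division into absorbing, non-abelian and affine cases follows \cite{BK14,Zhu20}, and the device of merging singleton certificates by one term appears in \cite{CDG13,BG26}. Theorem~\ref{thm:bz} itself is not used.

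\section{Notation and definitions}

\subsection{Structures and height 1 conditions}
Structures are relational and at most countable. A \emph{template} has a finite signature, with positive arities. An \emph{instance} of $\CSP(\rel B)$ is a finite structure in that signature, and its elements are called \emph{variables}. A \emph{partial solution} is a homomorphism from an induced substructure of the instance to $\rel B$. A \emph{polymorphism} is a homomorphism $\rel B^n\to\rel B$.

A \emph{height~1 condition} is a finite set of identities
\begin{equation}\label{eq:h1}
 f(x_{\pi(1)},\dots,x_{\pi(n)})\approx g(x_{\rho(1)},\dots,x_{\rho(m)}).
\end{equation}
A clone \emph{satisfies} it if the symbols can be interpreted in the clone so that the identities hold. It is \emph{trivial} if projections satisfy it. A clone satisfies a set of conditions if it satisfies each of them. A \emph{minion homomorphism} is an arity-preserving map between clones that preserves all identities \eqref{eq:h1}. We speak of satisfaction \emph{modulo} a permutation group if, on every finite set, the two sides of each identity agree after composing one side with some element of the group.

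\subsection{Model theory}
A structure is \emph{$\omega$-categorical} if its automorphism group has finitely many orbits on $n$-tuples for all $n$. A countable structure maps homomorphically to such a structure as soon as all its finite substructures do. A \emph{first-order reduct} of $\rel A$ has the same domain as $\rel A$, and its relations are first-order definable in $\rel A$. A structure is \emph{homogeneous} if isomorphisms between finite substructures extend to automorphisms. It is \emph{finitely bounded} if the finite structures embedding into it are described by finitely many forbidden substructures, its \emph{bounds}.

A topological group is \emph{extremely amenable} if each of its continuous actions on a non-empty compact Hausdorff space has a fixed point. We call $\rel A$ \emph{Ramsey} if $\Aut(\rel A)$ is extremely amenable. For ordered homogeneous structures this is equivalent to the Ramsey property of the class of finite substructures \cite{KPT05}. Open subgroups of extremely amenable groups, in particular stabilizers of tuples, are extremely amenable \cite{BPT13}.

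\subsection{Finite algebras}
The algebras in Section~\ref{sec:finite} are finite and \emph{idempotent}: $g(x,\dots,x)=x$ for all operations. Such an algebra is \emph{Taylor} if its term operations satisfy a non-trivial height~1 condition. A non-empty subuniverse $E$ \emph{absorbs} $A$ with respect to a term $g$ if $g(a_1,\dots,a_n)\in E$ whenever all but at most one of the $a_i$ lie in $E$. An algebra is \emph{absorption-free} if no proper subuniverse absorbs it. It is \emph{abelian} if the diagonal is a congruence class of its square. A relation is \emph{subdirect} if it projects onto every factor.

\begin{theorem}\label{thm:cited}
The following hold for finite algebras in the variety generated by a finite idempotent Taylor algebra.
\begin{enumerate}
\item \textup{(Absorption Theorem \cite{BK12}.)} If $A$ and $A'$ are absorption-free and a subdirect subalgebra $R\le A\times A'$ is connected as a bipartite graph, then $R=A\times A'$.
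\item \textup{(\cite{HM88}; see also \cite{BKS15}.)} An abelian algebra is polynomially equivalent to a module, and $x-y+z$ is one of its term operations.
\end{enumerate}
\end{theorem}

\section{A decreasing chain of sets of height 1 conditions}\label{sec:chain}

Let $V$ be a finite set of variables and $B$ a set of values. For a set $F$ of partial maps from $V$ to $B$, we write $F_K$ for the set of its members with domain $K$.

A \emph{weighting of level $k$} over a ring is a family $\mu=(\mu_K)$, indexed by the sets $K\subseteq V$ with $|K|\le k$. Here $\mu_K$ is a finite formal linear combination of maps $K\to B$, and restriction sends $\mu_K$ to $\mu_{K'}$ whenever $K'\subseteq K$. We write $\mu(t)$ for the coefficient of $t$. The \emph{mass} $|\mu|$ is the coefficient of the empty map; it is the sum of the coefficients of any $\mu_K$. A weighting is \emph{on} $F$ if its support is contained in $F$. Note that a member of the support extends, within the support, to every larger domain of size at most $k$.

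\begin{definition}\label{def:coherent}
A finite non-empty set $F$ of partial maps is \emph{$k$-coherent} if
\begin{enumerate}
\item[(C1)] $F$ is the support of a non-negative integer weighting of level $k$, and
\item[(C2)] for all $K$ and $t\in F_K$ there is an integer weighting $\mu$ of level $k$ on $F$ with $\mu_K=t$.
\end{enumerate}
A \emph{$k$-coherent family of an instance} is a $k$-coherent set of partial solutions. We say that \emph{coherence solves} $\CSP(\rel B)$ if, for some $k$, every instance with a $k$-coherent family is satisfiable.
\end{definition}

By (C1), $F$ is closed under restriction, and its members extend within $F$ to all larger domains of size at most $k$. The restrictions of one solution to sets of size at most $k$ form a $k$-coherent family.

\begin{lemma}\label{lem:image}
Let $F$ be $kr$-coherent on $V$. Suppose that each $y$ in a finite set $V'$ is assigned a set $\sigma(y)\subseteq V$ of size at most $r$ and a function $h_y$ on $F_{\sigma(y)}$. For $K\subseteq V'$ with $|K|\le k$, put $\sigma(K)=\bigcup_{y\in K}\sigma(y)$, and let $F'_K$ consist of the maps $y\mapsto h_y(t|_{\sigma(y)})$ with $t\in F_{\sigma(K)}$. Then $F'$ is $k$-coherent.
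\end{lemma}

\begin{proof}
The surjections $F_{\sigma(K)}\to F'_K$ commute with restriction. Apply them to the weightings in (C1) and (C2).
\end{proof}

Triviality of a height~1 condition $\Sigma$ is itself a constraint problem. The variables are the function symbols, and the value of a symbol is one of its argument positions. The identity \eqref{eq:h1} requires $\pi(t(f))=\rho(t(g))$ of an assignment $t$.

\begin{definition}
$\Theta_k$ is the set of height~1 conditions for which this problem has a $k$-coherent family.
\end{definition}

So $\Theta_k$ consists of the conditions that look trivial at level $k$, and $\Theta_k\supseteq\Theta_{k+1}$.

\begin{proposition}\label{prop:char}
For an $\omega$-categorical template $\rel B$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\Pol(\rel B)$ satisfies some $\Theta_k$;
\item[(b)] coherence solves $\CSP(\rel B)$.
\end{enumerate}
If $\rel B$ is a first-order reduct of a finitely bounded homogeneous structure $\rel H$, then they are also equivalent to:
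\begin{enumerate}
\item[(c)] $\Pol(\rel B)$ satisfies some $\Theta_k$ modulo $\Aut(\rel H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). Let $r$ bound the arities of $\rel B$, and let $F$ be a $kr$-coherent family of an instance. For $1\le|K|\le r$, take a symbol $f_K$ whose arguments are indexed by $F_K$. For $K'\subseteq K$, impose
\[
 f_{K'}\bigl((x_u)_{u\in F_{K'}}\bigr)\approx f_K\bigl((x_{t|_{K'}})_{t\in F_K}\bigr).
\]
This condition is in $\Theta_k$ by Lemma~\ref{lem:image}, so polymorphisms satisfy it. Define $s_K(v)=f_K((t(v))_{t\in F_K})$ for $v\in K$. The maps $s_K$ are partial solutions, and $s_K|_{K'}=s_{K'}$. Their union is a solution.

(c)$\Rightarrow$(b). Choose $r\ge3$ larger than the arities of $\rel B$ and $\rel H$ and the sizes of the bounds. The same construction gives partial solutions such that $s_K|_{K'}$ and $s_{K'}$ lie in the same orbit of $\Aut(\rel H)$. Identify variables $x,y$ whenever $s_{\{x,y\}}$ does; this is an equivalence relation since $r\ge3$. The maps $s_K$ then induce a well-defined structure on the quotient in the signature of $\rel H$. It contains no bound, so it embeds into $\rel H$. By homogeneity, the resulting assignment agrees with each $s_K$ up to an automorphism. Hence it is a solution. The implication (a)$\Rightarrow$(c) is trivial.

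(b)$\Rightarrow$(a). Let $k\ge2$ witness (b), and let $F$ witness $\Sigma\in\Theta_{k+1}$. Take a copy $\{f\}\times\rel B^n$ for each $n$-ary symbol $f$ of $\Sigma$. In the disjoint union, identify $(f,a\circ\pi)$ with $(g,a\circ\rho)$ for every identity \eqref{eq:h1} and every assignment $a$ of its variables. A homomorphism from the quotient to $\rel B$ is a solution of $\Sigma$ in $\Pol(\rel B)$. It therefore suffices to find a $k$-coherent family for each finite substructure of the quotient.

If $(f,a)$ and $(g,b)$ are identified, then $a_{t(f)}=b_{t(g)}$ for all $t\in F$ defined on $f$ and $g$. This holds for the generating pairs, and it is transitive because members of $F$ on two symbols extend to any third. Choose a representative $(f,a)$ of each element, and apply Lemma~\ref{lem:image} to the functions $t\mapsto a_{t(f)}$. The resulting maps are partial solutions. Indeed, each related tuple comes from one copy $\{g\}\times\rel B^m$, and $t$ can be extended to $g$.
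\end{proof}

\section{The size of samples is irrelevant}\label{sec:algorithm}

Fix $k$ and a template $\rel B$ that is a first-order reduct of an $\omega$-categorical Ramsey structure with automorphism group $G$. Given an instance, let $\Omega$ be the set of its partial solutions on at most $k$ variables. The group $G$ acts on $\Omega$, and $G_t$ denotes the stabilizer of $t$. Both groups have polynomially many orbits on $\Omega$. These orbits, and the restriction maps between them, can be read off finite tables that depend only on $\rel B$, $G$ and $k$. All weightings in this section have level $k$.

\subsection{A monotone operator}
Let $\|\mu^-\|$ be the sum of the absolute values of all negative coefficients of $\mu$. For $U\subseteq\Omega$, let $\Gamma(U)$ be the set of all $t\in\Omega$, with domain $K$ say, for which there are integer weightings $\mu,\nu$ on $U$ with
\[
 \mu_K=t\qquad\text{and}\qquad \nu(t)>\|\nu^-\|.
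\]
The operator $\Gamma$ is monotone and commutes with $G$, and $\Gamma(U)\subseteq U$. It is also \emph{finitary}: if $t\in\Gamma(U)$, then $t\in\Gamma(S)$ for a finite $S\subseteq U$.

\begin{lemma}\label{lem:fixed}
A finite non-empty $F\subseteq\Omega$ is $k$-coherent if and only if $F\subseteq\Gamma(F)$.
\end{lemma}

\begin{proof}
Only the derivation of (C1) from $F\subseteq\Gamma(F)$ needs proof. If (C1) fails, then linear programming duality gives a non-zero $s\colon F\to\mathbb R_{\ge0}$ orthogonal to all weightings on $F$. Choose $t$ with $s(t)$ maximal, and $\nu$ on $F$ with $\nu(t)>\|\nu^-\|$. Then
$0=\sum_u s(u)\nu(u)\ge s(t)(\nu(t)-\|\nu^-\|)>0$, a contradiction.
\end{proof}

To evaluate $\Gamma$ we lift solutions of linear equations from orbits to elements. For a group $H$ acting on a set $X$, let $\pi\colon\Z[X]\to\Z[X/H]$ be the map of free abelian groups that sends each element to its orbit. An equivariant homomorphism $M\colon\Z[X]\to\Z[Y]$ induces a homomorphism $\overline M$ with $\overline M\pi=\pi M$.

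\begin{lemma}\label{lem:lift}
Let $H$ be extremely amenable and act on $X$ and $Y$ with open stabilizers. Let $M$ be as above, and let $b\in\Z[Y]$ be fixed by $H$. If $\overline M\bar z=\pi b$, then there is $z\in\Z[X]$ with $Mz=b$ and $\pi z=\bar z$.
\end{lemma}

\begin{proof}
Otherwise some homomorphism $\chi\colon\Z[Y]\oplus\Z[X/H]\to\mathbb R/\Z$ vanishes on all pairs $(Mz,\pi z)$ and takes a value $c\ne0$ at $(b,\bar z)$. The homomorphisms with these properties, for this $c$, form a non-empty compact space on which $H$ acts continuously. So we may take $\chi$ to be invariant. Then $\chi(y,\bar z)$ depends only on $\pi y$. For any $z$ with $\pi z=\bar z$ we have $\pi Mz=\pi b$, and hence $c=\chi(Mz,\pi z)=0$.
\end{proof}

\begin{lemma}\label{lem:evaluate}
Given the orbit of $t\in\Omega$ and a $G_t$-invariant set $U\subseteq\Omega$, as a list of $G_t$-orbits, one can decide in polynomial time whether $t\in\Gamma(U)$.
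\end{lemma}

\begin{proof}
We may assume $t\in U$. Put $H=G_t$. The integer weightings on $U$ form the kernel of an $H$-equivariant homomorphism $M$ on $\Z[U]$, which records the differences between $\mu_{K'}$ and the restriction of $\mu_K$. The requirement $\mu_K=t$ adds equivariant equations whose right-hand side is fixed by $H$. By Lemma~\ref{lem:lift}, $\mu$ exists if and only if the corresponding system on orbits has an integer solution. This system has polynomial size.

We claim that $\nu$ exists if and only if some $\bar z\in\ker\overline M$ satisfies $\bar z(\{t\})>\|\bar z^-\|$. If $\nu$ exists, take $\bar z=\pi\nu$. Suppose that it does not. Then the functional $\nu\mapsto\nu(t)$ on real weightings on $U$ is dominated by the sublinear function $\|\nu^-\|$. Extend it to $\mathbb R[U]$ by the Hahn--Banach theorem. The extension takes values in $[-1,0]$ on $U$, so there is $s\colon U\to[0,1]$ with
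\[
 \nu(t)=-\sum_u s(u)\nu(u)\qquad\text{for all weightings $\nu$ on $U$}.
\]
These functions $s$ form a compact $H$-invariant set, so we may take $s$ constant on orbits. By Lemma~\ref{lem:lift}, every $\bar z\in\ker\overline M$ is $\pi\nu$ for a weighting $\nu$ on $U$. The displayed equation now gives $\bar z(\{t\})\le\|\bar z^-\|$. This proves the claim.

Thus we have to solve one system of integer linear equations and one linear program. Both take polynomial time \cite{Sch86}.
\end{proof}

\subsection{Invariant refutations}

\begin{lemma}\label{lem:order}
Suppose that the instance has no $k$-coherent family. Then $\Omega$ has a $G$-invariant linear order $\prec$ such that, whenever $t\in\Gamma(U)$, some $u\in U$ satisfies $u\prec t$.
\end{lemma}

\begin{proof}
Consider the linear orders on $\Omega$ in which $\min S\notin\Gamma(S)$ for every finite non-empty $S$. They form a closed $G$-invariant subset of the compact space of all linear orders. To see that this subset is non-empty, it suffices to meet the requirements for all $S$ inside one finite set $S_0$. By Lemma~\ref{lem:fixed}, every finite non-empty set $S'$ has an element outside $\Gamma(S')$. Starting with $S_0$, remove such elements one at a time. By monotonicity, the order of removal has the required property.

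Extreme amenability gives an invariant order in this subset. The conclusion follows because $\Gamma$ is finitary.
\end{proof}

\subsection{A game on orbits}
Order the variables, so that each $t\in\Omega$ is given by its domain and a tuple $\bar t$ of length at most $k$. Let $\Lambda$ be the finite set of $G$-orbits of pairs of such tuples. We view its elements as binary relations on tuples. A non-empty word over $\Lambda$ is \emph{closed} if the composition of its letters contains a pair $(a,a)$. The composition then contains $(a',a')$ for every $a'$ in the orbit of $a$. There are finitely many invariant binary relations on these tuples, so the closed words form a regular language. It does not depend on the instance.

Builder and Refuter play on the $G$-orbits of $\Omega$, starting at the empty map. At the orbit of $t$, Builder names a $G_t$-invariant set $U$ with $t\in\Gamma(U)$, and loses if there is none. Refuter names a $G_t$-orbit in $U$, say that of $u$. The play moves to the $G$-orbit of $u$, and the orbit of $(\bar t,\bar u)$ is written down as a letter. These moves amount to naming $G$-orbits of pairs $(t,u)$, so the choice of the representative $t$ does not matter. Builder wins an infinite play if a suffix of the written word is a concatenation of closed words.

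\begin{lemma}\label{lem:game}
Builder has a winning strategy if and only if the instance has a $k$-coherent family.
\end{lemma}

\begin{proof}
Let $F$ be a $k$-coherent family. Builder keeps a representative $t\in F$ of the current position and plays $U=G_tF$. Refuter's orbit contains some $u\in F$, which becomes the next representative. Since $F$ is finite, some representative occurs infinitely often. The words between its consecutive occurrences are closed.

If there is no such family, take $\prec$ from Lemma~\ref{lem:order}. Refuter always chooses the orbit of some $u\prec t$. Suppose that Builder wins the resulting play. Among the infinitely many boundaries between the closed words, two occur at the same position. Let $t$ represent this position. The composition of the letters between the two boundaries contains $(\bar t,\bar t)$. Take intermediate tuples that witness this, and attach to them the domains that occurred in the play. Since $\prec$ is invariant, we obtain $t\succ\cdots\succ t$, a contradiction.
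\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
The winning condition is a fixed $\omega$-regular language. It is therefore recognized by a fixed deterministic parity automaton, with priorities $0,\dots,d$ say; see \cite{GTW02} for this and for the formula below. Add the state of the automaton to the positions of the game. There are still polynomially many positions. Let $C_i$ be the set of those with priority $i$. For a set $Z$ of positions, let $\operatorname{Pre}(Z)$ be the set of positions from which Builder can force the next position into $Z$. Builder's winning region is
\[
 \eta_d Z_d\cdots\eta_0 Z_0.\ \bigcup_{i\le d}\bigl(C_i\cap\operatorname{Pre}(Z_i)\bigr),
\]
where $\eta_i$ is a greatest fixed point for even $i$ and a least fixed point for odd $i$. As $d$ is constant, this takes polynomially many evaluations of $\operatorname{Pre}$.

A position represented by $t$ lies in $\operatorname{Pre}(Z)$ if and only if $t\in\Gamma(U)$, where $U$ is the $G_t$-invariant set of all $u$ whose choice would lead into $Z$. Lemma~\ref{lem:evaluate} decides this. The theorem follows from Lemma~\ref{lem:game}.
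\end{proof}

\section{Finite templates}\label{sec:finite}

In this section $D$ is a finite set and all operations on $D$ are idempotent. We only use the reductions of (C2) modulo primes.

\begin{definition}
A \emph{$k$-system} is a non-empty set $F$ of partial maps from $V$ to $D$, with domains of size at most $k$, that is closed under restriction and has the following property. For every $t\in F_K$ and every prime $q$, there is a weighting $\mu$ of level $k$ on $F$ over $\mathbb F_q$ with $\mu_K=t$.
\end{definition}

All restriction maps $F_K\to F_{K'}$ of a system are surjective. We identify $F_{\{x\}}$ with a subset $F_x$ of $D$.

\begin{theorem}\label{thm:finite}
Let $\clo D$ be an idempotent Taylor clone on $D$. For every $r$ there is $k$ with the following property. For every $k$-system $F$ closed under $\clo D$, there is $s\colon V\to D$ with $s|_K\in F_K$ whenever $|K|\le r$.
\end{theorem}

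We shrink all sets $F_x$ to singletons in a bounded number of rounds. Each round lowers the level, but by an amount that never depends on $V$ or $F$. Two constructions are used throughout.

First, an operation $g$ acts pointwise on maps with a common domain, and hence multilinearly on weightings:
\[
 g(\mu^1,\dots,\mu^n)_K=\sum_{u_1,\dots,u_n\in D^K}\mu^1(u_1)\cdots\mu^n(u_n)\,g(u_1,\dots,u_n).
\]
Masses multiply. It follows that the closure of a $k$-system under a clone is a $k$-system.

Second, we can condition on $t\in F_T$. Let $F^t$ consist of the maps $u$ on at most $k-|T|$ variables such that $u\cup t$ is a map in $F$. If $\mu$ is a weighting on $F$, then $\mu^t(u)=\mu(u\cup t)$ defines a weighting on $F^t$ of mass $\mu(t)$, whose level is lower by $|T|$. At that level, $\mu=\sum_{t\in F_T}\mu^t$. Conditioning the weightings of $F$ shows that $F^t$ is a $(k-|T|)$-system contained in $F$. By idempotence, it is closed under every operation under which $F$ is closed. A weighting $\nu$ of mass $1$ on $F^t$ has $\nu_T=t$.

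\subsection{Absorption}

\begin{lemma}\label{lem:absorption}
Let $\clo C$ be an idempotent clone on $D$. For all $\ell\ge r\ge1$ there is $k$ such that every $k$-system $F$ closed under $\clo C$ contains an $\ell$-system $F'$, closed under $\clo C$, in which $F'_K$ is absorption-free whenever $|K|\le r$.
\end{lemma}

\begin{proof}
Call the sets of at most $r$ variables \emph{nodes}. We first describe one round, for a fixed $n$-ary $g\in\clo C$ with $n\ge2$; absorption refers to $g$. The round produces an $\ell$-system $F'$ such that each $F'_T$ is an absorbing subuniverse of $F_T$. Moreover, $F'_K\ne F_K$ for every node $K$ at which $F_K$ has a proper absorbing subuniverse.

Suppose that absorbing subuniverses $E_K\le F_K$ have been chosen for some nodes. A map \emph{respects} a set $Y$ of chosen nodes if its restriction to every $K\in Y$ inside its domain lies in $E_K$. Call $t\in F_T$, with $|T|\le\ell$, \emph{good} if for every set $Y$ of fewer than $n$ chosen nodes, some extension of $t$ in $F_{T\cup\bigcup Y}$ respects $Y$.

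\emph{Claim.} If $t$ is good, $q$ is prime, and $Y$ is any set of chosen nodes, then $F^t$ carries a weighting over $\mathbb F_q$ of mass $1$ and level $k-\ell-nr$ whose whole support respects $Y$.

If $|Y|<n$, take an extension $t'$ as above and any weighting of mass $1$ on $F^{t'}$. Otherwise pick distinct $K_1,\dots,K_n\in Y$. By induction there are weightings $\mu^i$ for $Y\setminus\{K_i\}$, and $g(\mu^1,\dots,\mu^n)$ works for $Y$. This proves the claim.

We now choose proper subuniverses $E_K$ one at a time, keeping the empty map good. Let $K$ be a new node at which a proper absorbing subuniverse exists. For a set $Y$ of fewer than $n$ chosen nodes, let $E(Y)$ consist of the restrictions to $K$ of the maps in $F_{K\cup\bigcup Y}$ that respect $Y$. This is an absorbing subuniverse of $F_K$. By the claim for the empty map, any two sets $E(Y)$ intersect, provided $k$ is large. If some $E(Y)$ is proper, let it be $E_K$. Otherwise let $E_K$ be any proper absorbing subuniverse. In both cases $E_K$ meets every $E(Y)$, so the empty map stays good.

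At the end let $F'$ be the set of good maps. It is closed under restriction. Each $F'_T$ is an intersection of projections of absorbing subuniverses, and $F'_K\subseteq E_K$ at chosen nodes. In the support of a weighting from the claim, every map on at most $\ell$ variables is good, because it extends within that support. Hence $F'$ is an $\ell$-system, and the round is complete.

There are finitely many subalgebras of $D^i$ with $i\le r$. Choose a finite list of operations that witnesses proper absorption in all those that have it, and perform a round for each operation on the list. During such a pass, every $F_K$ at a node either is absorption-free and stays unchanged, or shrinks. So $|D|^r$ passes suffice.
\end{proof}

\subsection{Non-abelian quotients}
In this subsection, algebras belong to the variety generated by the Taylor algebra $(D,\clo D)$. The following facts are well known.

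\begin{lemma}\label{lem:simple}
Let $S$ be finite, simple and absorption-free.
\begin{enumerate}
\item If $A$ is finite and absorption-free, then a subdirect $R\le A\times S$ is either full or the graph of a map $A\to S$.
\item If $S$ is not abelian, then a subdirect $R\le S^n$ contains every tuple all of whose binary projections lie in those of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Being connected in the bipartite graph $R$ is a congruence of $S$. If it is total, apply Theorem~\ref{thm:cited}(1). Otherwise it is equality, and $R$ is a graph.

(2) By (1), each binary projection is full or a bijection. After deleting redundant coordinates we may assume that all are full, and must show $R=S^n$. In a counterexample with $n$ minimal, $n\ge3$ and all proper projections are full. A product of absorption-free idempotent algebras is absorption-free: consider the projection and the fibres of an absorbing subuniverse. So, by (1), each coordinate of $R$ is a function of the others. Fixing $n-3$ coordinates gives a homomorphism $h\colon S^2\to S$ that is bijective in each argument. A fibre of $h$ is the graph of an automorphism $\sigma$. The diagonal is then a fibre of the homomorphism $h(x,\sigma y)$, so $S$ is abelian.
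\end{proof}

\begin{lemma}\label{lem:nonabelian}
Let $E\le D$ have a quotient $S=E/\theta$ that is simple, absorption-free and not abelian. Let $\ell\ge1$, and let $F$ be a $(2\ell+4)$-system closed under $\clo D$ in which $F_T$ is absorption-free for $|T|\le\ell$. Then $F$ contains an $\ell$-system $F'$ such that $F'_x$ lies in one $\theta$-class whenever $F_x=E$.
\end{lemma}

\begin{proof}
Let $X=\{x:F_x=E\}$. Values at variables in $X$ are read modulo $\theta$. For $x,y\in X$, the relation induced on $S$ by $F_{\{x,y\}}$ is full or a bijection. Considering triples shows that the bijections are compatible with composition. Hence there is $w\in S^X$ that satisfies all these relations. Call $t\in F_T$, with $|T|\le\ell$, \emph{good} if for all $x,y\in X$ it has an extension in $F$ with values $w_x,w_y$ at $x,y$. The good maps are closed under restriction and include the empty map.

Fix a good $t\in F_T$ and a prime $q$. We construct a weighting over $\mathbb F_q$ on $F^t$, of mass $1$ and level $\ell+2$, whose support agrees with $w$. The maps on at most $\ell$ variables in this support are then good, so the good maps form the required system.

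By Lemma~\ref{lem:simple}(1) for $A=F_T$, the image of $F^t_x$ in $S$ is either $\{w_x\}$ or $S$. Let $X'$ be the set of variables of the second kind; we may assume it is non-empty. List all maps $u_1,\dots,u_N$ in the sets $F^t_{\{x,y\}}$ with $x,y\in X'$. Choose a weighting $\mu^i$ of mass $1$ and level $\ell+2$ on $F^{t\cup u_i}$. Let $Z$ be the set of pairs $(x,a)\in X'\times S^N$ such that each $a_i$ lies in the image of $F_x^{t\cup u_i}$. Let $R\le S^Z$ be generated by the $N$ functions $(x,a)\mapsto a_i$.

For $(x,a),(y,b)\in Z$, the pairs $(a_i,b_i)$ include all pairs induced by $F^t_{\{x,y\}}$. Thus $R$ is subdirect, and by Lemma~\ref{lem:simple}(2) it contains the function $(x,a)\mapsto w_x$. So some $g\in\clo D$ satisfies $g(a)=w_x$ for all $(x,a)\in Z$. The weighting $g(\mu^1,\dots,\mu^N)$ is as required.
\end{proof}

\subsection{Affine quotients}
Fix a prime $p$ and an idempotent $(p+1)$-ary operation $f$ on $D$. A map $\varphi$ from a set closed under $f$ to $\Fp$ is \emph{additive} if $\varphi(f(u_0,\dots,u_p))=\sum_i\varphi(u_i)$.

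\begin{lemma}\label{lem:affine}
For every $r\ge1$ there is $k$ such that every $k$-system $F$ closed under $f$ contains an $r$-system $F'$ with the following property: for each $x$, all additive maps on $F_x$ are constant on $F'_x$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:absorption} to the clone generated by $f$. We may then assume that $F_T$ is absorption-free for this clone whenever $|T|\le2r$, with $k$ still as large as we need. Nodes are again the sets of at most $r$ variables. Weightings are over $\Fp$, except in Step~2.

Fix a weighting $\mu^\circ$ of level $k$ and mass $1$ on $F$. The \emph{mean} of a function $\varphi$ on $F_K$ under $\mu$ is $\sum_{u\in F_K}\mu(u)\varphi(u)$. For a node $K$, let $\Phi_K$ be the space of additive maps on $F_K$ with mean $0$ under $\mu^\circ$, and let $F'_K$ be their common zero set. Every additive map differs from a member of $\Phi_K$ by a constant, and so is constant on $F'_K$. The set $F'$ is closed under restriction and contains the empty map.

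Fix $t\in F'_T$. It remains to find, for every prime $q$, a weighting over $\mathbb F_q$ of level $r$ and mass $1$ on $F^t\cap F'$. Let $\Phi$ be the disjoint union of the sets $\Phi_K$, and put $W=\Fp^{\Phi}$. Write $e(\mu)\in W$ for the vector of means under $\mu$.

\medskip\noindent\emph{Step 1: means.}
Let $|K|\le2r$, and fix a level between $r$ and $k-|K|$. For $u\in F_K$, let $L_u$ and $W_u$ be the sets of vectors $e(\mu)$ for weightings $\mu$ of this level on $F^u$ with mass $1$ and mass $0$, respectively. Then $L_u$ is a coset of the subspace $W_u$. By additivity, for $u=f(u_0,\dots,u_p)$ we have
\[
 L_u\supseteq L_{u_0}+\dots+L_{u_p},\qquad W_u\supseteq W_{u_i}\quad(0\le i\le p).
\]
Thus every set $\{u:W_u\supseteq W_{u'}\}$ absorbs $F_K$, and so equals $F_K$. Consequently,
\begin{equation}\label{eq:constant}
 \text{$W_u$ does not depend on $u\in F_K$.}
\end{equation}

Take $K=T$ and level $k-r$. If a linear form $\lambda$ on $W$ vanishes on $W_t$, then $\psi(u)=\lambda(L_u)$ is a well-defined additive map on $F_T$. Conditioning $\mu^\circ$ on each $u\in F_T$ gives
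\[
 0=\lambda(e(\mu^\circ))=\sum_{u\in F_T}\mu^\circ(u)\psi(u).
\]
So $\psi\in\Phi_T$, and $\psi(t)=0$. As this holds for all such $\lambda$, we get $0\in L_t$. In other words, $F^t$ carries a weighting $\nu^\circ$ of level $k-r$ and mass $1$ with $e(\nu^\circ)=0$.

\medskip\noindent\emph{Step 2: primes $q\ne p$.}
Let $\Psi_K$ be the space of additive maps on $F^t_K$ with mean $0$ under $\nu^\circ$. It contains the restrictions of the maps in $\Phi_K$. Let $\zeta$ be a primitive $p$-th root of unity in an extension of $\mathbb F_q$. For a weighting $\mu$ of level $r$ on $F^t$ over $\mathbb F_q$, nodes $K'\subseteq K$, and $\varphi\in\Psi_K$, put
\[
 \mu[\varphi,K']=\sum_{u\in F_K^t}\zeta^{\varphi(u)}\mu(u)\,u|_{K'}.
\]
By additivity, $f(\mu^0,\dots,\mu^p)[\varphi,K']=f(\mu^0[\varphi,K'],\dots,\mu^p[\varphi,K'])$. This vanishes as soon as one argument does.

Suppose that $\varphi$ does not factor through restriction to $K'$. Then it is non-constant on some fibre of this restriction. The fibre is closed under $f$, so it contains elements $u_c$ with $\varphi(u_c)=c$ for all $c\in\Fp$. Take $p$ weightings whose $K$-components are the $u_c$. Their average $\mu$ has mass $1$ and $\mu[\varphi,K']=0$. Combining all these averages by a term built from $f$, we obtain one $\mu$ of mass $1$ for which this holds for all such pairs $(\varphi,K')$.

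Define $\mu'_K=\sum_{\varphi\in\Psi_K}\mu[\varphi,K]$. The members of $\Psi_K$ that do factor through $K'$ correspond bijectively to the members of $\Psi_{K'}$. Hence $\mu'$ is a weighting, and it has mass $1$. Finally, $\mu'(u)=|\Psi_K|\,\mu(u)$ if all of $\Psi_K$ vanishes at $u$, and $\mu'(u)=0$ otherwise. So $\mu'$ is a weighting over $\mathbb F_q$ on $F^t\cap F'$.

\medskip\noindent\emph{Step 3: higher moments.}
We turn to $q=p$. Polynomial functions on $W$ act on weightings as follows. Let $P$ be the product of the coordinates $\varphi_1,\dots,\varphi_j$, where $\varphi_i\in\Phi_{K_i}$. Then
\[
 (P\mu)_K=\sum_{u\in F_{K\cup K_1\cup\dots\cup K_j}}\varphi_1(u|_{K_1})\cdots\varphi_j(u|_{K_j})\,\mu(u)\,u|_K .
\]
Extend this linearly. The level drops by at most $r\deg P$, we have $(PP')\mu=P(P'\mu)$, and weightings on a system $F^u$ stay on $F^u$.

Let $I$ be the augmentation ideal of the group algebra $\Fp[W]$, whose basis elements we write as $[v]$. Put $R_j=\Fp[W]/I^{j+1}$; the image of $I$ in $R_j$ is again denoted by $I$. A function on $W$ has degree at most $j$ exactly when all its $(j+1)$-fold differences vanish. So $R_j$ is dual to the space of these functions. The \emph{$j$-jet} of $\mu$ at $K$ is the linear map $P\mapsto(P\mu)_K$ on this space. We view it as an element of $\Fp[F_K]\otimes R_j$, where $\sum_v n_v\otimes[v]$ stands for $P\mapsto\sum_vP(v)n_v$. The jet at $K=\emptyset$ is the \emph{$j$-law} of $\mu$. The $1$-law records exactly the mass and the means. We use two facts.
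\begin{enumerate}
\item[(J1)] The jet of $f(\mu^0,\dots,\mu^p)$ is obtained by applying $f$, extended $R_j$-multilinearly, to the jets of the $\mu^i$. In particular, laws multiply. This follows by expanding $P(v_0+\dots+v_p)$ and using additivity.
\item[(J2)] Let $W'\le W$ and $v\in W$. Suppose that a $j$-jet vanishes on $(\lambda-\lambda(v))P$ whenever $\lambda$ is a linear form vanishing on $W'$ and $\deg P<j$. Then it can be written as $\sum_{v'\in v+W'}n_{v'}\otimes[v']$. If moreover $v=0$ and the jet sends all $P$ with $P(0)=0$ into a subspace $N$, then we can take $n_{v'}\in N$ for $v'\ne0$. Indeed, the jet factors through restriction of functions to $v+W'$, and we extend it linearly to all functions on that set.
\end{enumerate}

\medskip\noindent\emph{Step 4: prescribing the law.}
Let $\mu$ have mass $1$ on a system $F^u$, and put $v=e(\mu)$. We claim that $F^u$ carries a weighting with $j$-law $[v]$, at a loss of level that depends only on $j$ and $r$.

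For $j=1$ take $\mu$. For $j\ge2$ we may assume by induction that $\mu$ has level $\ell$ and $j$-law $[v]+\eta$ with $\eta\in I^j$. Let $W'$ be the space of vectors $e(\alpha)$ for weightings $\alpha$ of mass $0$ and level $\ell-jr$ on $F^u$. If $\lambda$ vanishes on $W'$, then $\lambda(e(\alpha))=|\alpha|\lambda(v)$ for every weighting $\alpha$ of this level on $F^u$. Taking $\alpha=P\mu$ verifies the hypothesis of (J2). So $[-v]\eta$ lies in the image of $\Fp[W']$.

Applying a linear retraction $W\to W'$ shows that $\eta$ is, in $R_j$, a linear combination of products $([v_1]-1)\cdots([v_j]-1)$ with $v_i\in W'$. Modulo $I^2$, each factor is the law of a weighting $\alpha_i$ of mass $0$. Apply a term built from $f$ to $\alpha_1,\dots,\alpha_j$, each used once, and fill the remaining arguments with $\mu$. By (J1), the $j$-law of the result is the given product. Subtracting the corresponding linear combination from $\mu$ proves the claim.

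\medskip\noindent\emph{Step 5: the prime $p$.}
For a node $K$, let $M_K=\Fp[F_K^t]$, and let $M^0_K$ be its subspace of vectors with coefficient sum $0$. A \emph{translation} is a linear map on $M_K$ obtained by fixing all but one argument of $f$ to elements of $F^t_K$. Let $A_K$ be the unital algebra generated by the translations, and $\rad A_K$ its Jacobson radical. We prove the following by induction on $i$.
\begin{enumerate}
\item[$(*_i)$] For all $j$ and $\ell$, if $k$ is large enough, then $F^t$ carries a weighting $\nu$ of mass $1$ and level at least $\ell$ whose $j$-jet at each node $K$ lies in
\[
 M_K\otimes1+N_K\otimes I,\qquad\text{where }N_K=(\rad A_K)^iM_K^0 .
\]
\end{enumerate}
This finishes the proof. For $i=|D|^r$ all $N_K$ vanish. With $j=1$ we get $\varphi(u)\nu(u)=0$ for all $u\in F^t_K$ and $\varphi\in\Phi_K$. So at level $r$ the weighting $\nu$ is on $F'$.

Step~4 applied to $\nu^\circ$ gives $(*_0)$. To prove $(*_{i+1})$ for $j$, take $\nu$ from $(*_i)$ for $j^+=2j+p|D|^r$, of large level $\ell$. The plan is to shift each part of $\nu$ back to the origin of $W$.

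Let $W_0$ be the space of vectors $e(\alpha)$ for all weightings $\alpha$ of level $\ell-j^+r$ on $F^t$. If $\lambda$ vanishes on $W_0$ and $\deg P<j^+$, then $(\lambda P\nu)(u)=\lambda(e((P\nu)^u))=0$ for all $u\in F_K^t$. By (J2), the $j^+$-jet of $\nu$ at $K$ has the form
\begin{equation}\label{eq:jet}
 \sum_{v\in W_0}n_v\otimes[v],\qquad n_v\in N_K\ \text{ for }v\ne0.
\end{equation}
Use the notation of Step~1 at level $\ell-(j^++1)r$. By \eqref{eq:constant} for $T\cup K$, the space $W_K:=W_{t\cup b}$ does not depend on $b\in F^t_K$. The decomposition $\alpha=\sum_b\alpha^b$ shows that $W_0\cap W_K$ has codimension at most $|D|^r$ in $W_0$. By Step~4 there is a level $\ell'$, with $\ell-\ell'$ bounded, at which every $b\otimes[v]$ with $b\in F^t_K$ and $v\in L_{t\cup b}$ is the $j$-jet at $K$ of a weighting on $F^t$.

Let $\mathcal A$ be the free unital $\Fp$-algebra with one generator for each way of filling all but one argument of $f$ with weightings of level $\ell'$ on $F^t$. It acts on weightings through the remaining argument. By (J1), it acts on $j$-jets at $K$ through a homomorphism $\mathcal A\to A_K\otimes R_j$. Modulo $I$, this homomorphism is onto $A_K$. Call a simple quotient algebra $Q$ of $A_K$ \emph{active} if some translation is non-zero in it. Each active $Q$ gives a homomorphism $\rho_Q\colon\mathcal A\to Q\otimes R_j$, and a maximal ideal $\mathfrak m_Q$, the kernel of $\mathcal A\to Q$. We need three observations.
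\begin{enumerate}
\item[(i)] \emph{$\rho_Q(\mathcal A)$ contains $1\otimes[v]$ for all $v\in W_K$.} The elements $x\in\rho_Q(\mathcal A)$ with $x(1\otimes[v])\in\rho_Q(\mathcal A)$ for all $v\in W_K$ form an ideal. If $a$ is a translation with parameters $b_1,\dots,b_p$, then this ideal contains $a\otimes[v_1+\dots+v_p]$ for $v_h\in L_{t\cup b_h}$. Since $Q$ is simple and active, the ideal maps onto $Q$. So it contains the sum of $1$ and a nilpotent element, and therefore contains $1$.
\item[(ii)] \emph{If $\mathfrak m_Q=\mathfrak m_{Q'}$, where $Q$ and $Q'$ belong to nodes $K$ and $K'$, then $\rho_Q=\rho_{Q'}$ under the induced isomorphism $Q\cong Q'$.} Every element of $F^t_{K\cup K'}$ is a component of a weighting of level $\ell'$. Hence the image $C$ of $\mathcal A$ in $A_K\times A_{K'}$ contains the pairs of translations induced by parameters from $F^t_{K\cup K'}$. Computing jets at $K\cup K'$ shows that the pair of actions of each generator lies in $C\otimes R_j$. The image of $C$ in $Q\times Q'$ is the graph of the isomorphism.
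\item[(iii)] \emph{For distinct ideals $\mathfrak m_Q$, values in the algebras $\rho_Q(\mathcal A)$ can be prescribed independently.} The kernel of $\rho_Q$ contains $\mathfrak m_Q^{j+1}$. So these kernels are pairwise comaximal, and the Chinese remainder theorem applies.
\end{enumerate}

Choose one pair $(K,Q)$ for each ideal $\mathfrak m_Q$. Consider the function $W_0\to\rho_Q(\mathcal A)$ that sends $v$ to $1\otimes[-v]$ if $v\in W_K$, and to $0$ otherwise. It is well defined by (i). It has degree at most $j+p|D|^r$, because $v\mapsto[-v]\in R_j$ has degree at most $j$ and $W_0\cap W_K$ has codimension at most $|D|^r$. Lift the coefficients of these functions simultaneously by (iii). We obtain
\[
 X(v)=1+\sum_\beta P_\beta(v)X_\beta,\qquad X_\beta\in\mathcal A,\quad P_\beta(0)=0,\quad\deg P_\beta\le j^+-j .
\]
By (ii), $\rho_Q(X(v))\in Q\otimes[-v]$ for every active $Q$ and every $v\in W_0$.

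Extend the $P_\beta$ to $W$ without raising their degrees, and put $\nu'=\nu+\sum_\beta X_\beta(P_\beta\nu)$. By \eqref{eq:jet}, the $j$-jet of $P_\beta\nu$ at $K$ is $\sum_vP_\beta(v)\,n_v\otimes[v]$. So the $j$-jet of $\nu'$ at $K$ is
\[
 n_0\otimes1+\sum_{v\ne0}X(v)\bigl(n_v\otimes[v]\bigr).
\]
Let $J_K$ be the intersection of the kernels of the active quotients of $A_K$. The action of $X(v)$ at $K$, multiplied by $[v]$, lies in $A_K\otimes1+J_K\otimes I$. Hence the jet lies in $M_K\otimes1+J_KN_K\otimes I$. The mass of $\nu'$ is $1$, since $N_K$ is a submodule of $M_K^0$.

Finally put $\nu''=f(\nu',\dots,\nu')$, and expand its jet by (J1). Every term outside $M_K\otimes1$ has an argument from $J_KN_K\otimes I$. Its coefficient is therefore a linear combination of translations of elements of $J_KN_K$. For a translation $a$, the set $aJ_K$ vanishes in every simple quotient of $A_K$, active or not. So $aJ_K\subseteq\rad A_K$, and $\nu''$ witnesses $(*_{i+1})$. All losses of level were bounded in terms of $i,j,r,p$ and $|D|$.
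\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Go through the subalgebras $E\le D$ with $|E|\ge2$ in order of decreasing size. For each one we pass to a subsystem, closed under $\clo D$, in which no $F_x$ equals $E$.

First apply Lemma~\ref{lem:absorption}, with parameters large enough for what follows. If $E$ still occurs, it is absorption-free. Take a maximal congruence $\theta$ of $E$. Then $S=E/\theta$ is simple and absorption-free. If $S$ is not abelian, apply Lemma~\ref{lem:nonabelian}. If $S$ is abelian, then by Theorem~\ref{thm:cited}(2) and simplicity its group is an $\Fp$-vector space for some prime $p$. Composing $x-y+z$ with itself gives $f\in\clo D$ that acts on $S$ as $x_0+\dots+x_p$. The linear forms on $S$ induce additive maps on $E$, and we apply Lemma~\ref{lem:affine}. In both cases each $F_x$ that was equal to $E$ now lies in one $\theta$-class. These classes are subuniverses, so this remains true after closing under $\clo D$.

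The number of steps depends only on $D$. So for large $k$ we end with a subsystem of level at least $r$ in which every $F_x$ is a singleton. These singletons define $s$.
\end{proof}

\section{Identities imply tractability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:char}, either hypothesis on $\rel B$ implies that, for some $k$, an instance is satisfiable if and only if it has a $k$-coherent family. Theorem~\ref{thm:algorithm} gives item (1) and the final statement.

For (2), suppose that $\rel D$ has a Siggers polymorphism. Then so does its core $\rel D_0$. Composing it with an automorphism of $\rel D_0$ makes it idempotent, so the clone $\clo D$ of idempotent polymorphisms of $\rel D_0$ is Taylor. Map a $k$-coherent family of an instance into $\rel D_0$, and close it under $\clo D$. The result is a $k$-system of partial solutions. If $k$ is large, Theorem~\ref{thm:finite}, with $r$ the maximal arity of $\rel D$, gives a solution. By Proposition~\ref{prop:char}, $\Pol(\rel D)$ satisfies some $\Theta_k$.

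Conversely, a finite structure whose polymorphisms satisfy a non-trivial height~1 condition has a Siggers polymorphism \cite{Sig10,BOP18}. So it suffices to show that each $\Theta_k$ contains a non-trivial condition. Otherwise every clone would satisfy $\Theta_k$, and by (1) all Ramsey templates would have CSPs in \Ptime. But there is an infinite set of finite tournaments none of which embeds into another \cite{Hen72}. For each subset, consider the generic oriented graph omitting its members. Its expansion by a generic linear order is Ramsey \cite{NR77}. These templates have uncountably many different CSPs, whereas \Ptime\ is countable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
By Theorem~\ref{thm:main}(2), $\Pol(\rel D)$ satisfies some $\Theta_k$. Hence so does $\Pol(\rel B)$, modulo $\Aut(\rel H)$ in the second case. Apply Theorem~\ref{thm:main}(1).
\end{proof}

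The chain also accounts for other sources of tractability. An operation is \emph{block-symmetric} if its arguments are partitioned into blocks and it is invariant under permutations within each block. A template has \emph{bounded width} if its CSP is solved by a Datalog program.

\begin{proposition}\label{prop:examples}
Let $\rel B$ be an $\omega$-categorical template. Then $\Pol(\rel B)$ satisfies some $\Theta_k$ in each of the following cases:
\begin{enumerate}
\item $\rel B$ has bounded width;
\item $\rel B$ is a first-order reduct of a finitely bounded homogeneous structure $\rel H$, and has a polymorphism that is canonical with respect to $\rel H$ and satisfies the Siggers identity modulo $\Aut(\rel H)$;
\item $\rel B$ has block-symmetric polymorphisms whose smallest blocks are arbitrarily large;
\item every finite substructure of $\rel B$ maps homomorphically to a finite structure of bounded width that maps homomorphically to $\rel B$.
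\end{enumerate}
In particular, Ramsey templates as in \textup{(3)} or \textup{(4)} have CSPs in \Ptime.
\end{proposition}

\begin{proof}
We show that an instance with a $k$-coherent family $F$ is satisfiable when $k$ is large, and apply Proposition~\ref{prop:char}.

(1) By (C1), $F$ is a winning strategy for Duplicator in the existential $k$-pebble game. For $\omega$-categorical templates of bounded width and large $k$, this implies satisfiability \cite{BD13}.

(2) Take $r$ as in the proof of (c)$\Rightarrow$(b) in Proposition~\ref{prop:char}. It suffices to assign compatible $\Aut(\rel H)$-orbits of partial solutions to the $r$-tuples of variables. This is an instance over a fixed finite template on the orbits of $r$-tuples \cite{BM16}, on which the canonical operation induces a Siggers polymorphism. By Lemma~\ref{lem:image} it has a $\lfloor k/r\rfloor$-coherent family, so it is satisfiable by the finite case.

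(3) We argue as in \cite{BGWZ20}. Let $\lambda$ witness (C1), and let $\mu$ be an integer weighting of mass $1$ on $F$. Write $n=a|\lambda|+b$ with $0\le b<|\lambda|$. For large $n$, the weighting $a\lambda+b\mu$ is non-negative of mass $n$. It gives multisets of $n$ elements of each $F_K$, compatible with restriction. Fill each block of a polymorphism with the multiset of its size. The resulting partial solutions are compatible.

(4) The image of $F$ is a $k$-coherent family over a finite template of bounded width. Such templates have relational width $(2,3)$ \cite{Bar16}. So (C1) gives a solution once $k$ is at least $3$ and at least the maximal arity.
\end{proof}

The chain does not stabilize. Each $\Theta_k$ contains a non-trivial condition, and \cite{BMOOPW19} constructs a template that fails this condition and whose CSP is given by one forbidden graph. By Proposition~\ref{prop:examples}(1), that template satisfies a later member of the chain.

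\begin{question}\label{q:open}
Let $\rel B$ be a Ramsey template that satisfies the hypothesis of Conjecture~\ref{conj:bp}. Does $\Pol(\rel B)$ satisfy some $\Theta_k$?
\end{question}

By Theorem~\ref{thm:main}, the answer is positive for finite templates, and a positive answer in general would prove the conjecture for all Ramsey templates.

\end{document}
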